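\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ba}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\bfD}{\mathbf D}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Monopoles near the self-dual limit]{Magnetic monopoles do not bind near the self-dual limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
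We solve the ground state problem for the $SU(2)$ Yang-Mills-Higgs energy on $\R^3$, in every magnetic charge $k$, when the Higgs coupling lies in an interval $0<\lambda\le\lambda_*$ which does not depend on $k$. We prove that every configuration of charge $|k|\ge2$ has strictly more energy than $|k|$ single monopoles. We also prove that the 't Hooft-Polyakov monopole is the only critical point of charge one with energy near the Bogomolny bound. As a corollary, the infimum of the energy in charge $k$ is exactly $|k|$ times the 't Hooft-Polyakov mass, it is attained only for $|k|\le1$, and the 't Hooft-Polyakov monopole is the unique minimiser of charge one. No symmetry is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The \textit{Yang-Mills-Higgs energy} is a functional of an $SU(2)$-connection $A=A_j\,dx^j$ on $\R^3$ and a Higgs field $\Phi$ in the adjoint representation. We identify $\mathfrak{su}(2)$ with $(\R^3,\times)$, so that the covariant derivative, the curvature and the magnetic field are
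\[
\bfD_j=\partial_j+A_j\times,\qquad F_{jk}=\partial_jA_k-\partial_kA_j+A_j\times A_k,\qquad B_l=\tfrac12\epsilon_{ljk}F_{jk}.
\]
For a coupling constant $\lambda>0$, the energy is
\[
\cE[A,\Phi]:=\tfrac12\int_{\R^3}\Bigl(|B|^2+|\bfD\Phi|^2+\tfrac\lambda4(1-|\Phi|^2)^2\Bigr)\,dx,
\]
and its critical points solve
\begin{equation}\label{eq:YMH}\tag{YMH}
\epsilon_{ljk}\bfD_jB_k+\Phi\times\bfD_l\Phi=0,\qquad \bfD_j\bfD_j\Phi+\tfrac\lambda2(1-|\Phi|^2)\Phi=0 .
\end{equation}
A \textit{finite-energy configuration} is a pair $(A,\Phi)\in H^1_{\mathrm{loc}}(\R^3)$ with $\cE[A,\Phi]<\infty$. Its \textit{magnetic charge}
\[
k:=\tfrac1{4\pi}\int_{\R^3}B\cdot\bfD\Phi\,dx
\]
is an integer. We write $I_\lambda(k)$ for the infimum of the energy in charge $k$. Completing the square as in \cite{Bog} gives
\begin{equation}\label{eq:bog}
\cE[A,\Phi]=4\pi k+\tfrac12\int_{\R^3}\Bigl(|T|^2+\tfrac\lambda4(1-|\Phi|^2)^2\Bigr)\,dx,\qquad T:=B-\bfD\Phi .
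\end{equation}
We call $T$ the \textit{Bogomolny tension field}. In the \textit{self-dual limit} $\lambda=0$, the equation $T=0$ has solutions of every charge $k\ge0$ \cite{JT}, so all these classes contain minimisers.

For $\lambda>0$, the basic solution is the \textit{'t Hooft-Polyakov monopole} \cite{tH,Pol,TFS}. It is obtained by minimising the energy among \textit{hedgehogs} of charge one,
\begin{equation}\label{eq:hedgehog}
A_j=\frac{K(r)-1}{r^2}\,x\times e_j,\qquad \Phi=-H(r)\,\hat x,\qquad r=|x|,\quad \hat x=x/r .
\end{equation}
It has long been expected that this solution minimises the energy among all configurations of charge one, and that monopoles of like charge never form a bound state; see \cite[Chapter 8]{MS} and \cite{KKT}. We prove both statements on an interval of couplings. Our main result is the second of them.

\begin{theorem}[Absence of binding]\label{thm:main}
There is a constant $\lambda_*>0$ such that, for $0<\lambda\le\lambda_*$, every finite-energy configuration of charge $|k|\ge2$ satisfies
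\[
\cE[A,\Phi]>|k|\,I_\lambda(1).
\]
\end{theorem}

\begin{remark}
The constant $\lambda_*$ does not depend on $k$. This does not follow from an expansion in $\lambda$. Two monopoles at distance $\ell$ have interaction energy $O(1/\ell)$, which for large $\ell$ is below the error term of any expansion. Moreover, for $k\gg\lambda^{-1/2}$ the competitors need not have small tension in $L^2$, and may contain antimonopoles.
\end{remark}

\begin{theorem}[Uniqueness in charge one]\label{thm:unique}
There are constants $\epsilon_*,\lambda_*>0$ such that, for $0<\lambda\le\lambda_*$, the system \eqref{eq:YMH} has, up to translations and gauge transformations, at most one solution of charge one with $\cE\le4\pi+\epsilon_*$. Such a solution is a hedgehog.
\end{theorem}

Together these determine the ground states in every class.

\begin{corollary}[Ground states]\label{cor:ground}
There is a constant $\lambda_*>0$ such that, for $0<\lambda\le\lambda_*$ and all $k\in\Z$,
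\[
I_\lambda(k)=|k|\,I_\lambda(1),
\]
and the infimum is attained if and only if $|k|\le1$. Up to translations and gauge transformations, the only minimiser of charge one is the 't Hooft-Polyakov monopole. Its energy is $4\pi+2\pi\sqrt\lambda+o(\sqrt\lambda)$ as $\lambda\to0$.
\end{corollary}

\begin{remark}
The same description of the ground states is expected for every $\lambda>0$. We prove it only for $\lambda\le\lambda_*$, and we do not compute $\lambda_*$.
\end{remark}

\subsection{Previous results}

The hedgehog was found by 't Hooft \cite{tH} and Polyakov \cite{Pol}, and its existence was proved by Tyupkin-Fateev-Shvarts \cite{TFS}. At $\lambda=0$ it becomes the explicit solution of Prasad-Sommerfield \cite{PS}. Kirkman-Zachos \cite{KZ} formally expanded its energy for small $\lambda$. The evidence that monopoles repel comes from formal computations of the long-range force, such as that of Manton \cite{Man}, and from the numerical study of axially symmetric solutions of charges two and three by Kleihaus-Kunz-Tchrakian \cite{KKT}.

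The rigorous theory of general solutions of \eqref{eq:YMH} begins with Jaffe-Taubes \cite{JT}; see Cheng-Fadel-Lara \cite{CFL} for recent a priori estimates and gap theorems with $\lambda>0$. We know of no proof in the literature of either theorem above for any positive coupling. There are results of this type for planar solitons. Rivi\`ere \cite{Riv} studied the minimisation problem for strongly repulsive abelian vortices. Bernand-Mantel-Muratov-Simon \cite{BMS} described magnetic skyrmions near a self-dual limit, and Di Fratta-Muratov-Simon-Slastikov \cite{DMSS} recently proved their symmetry and uniqueness.

We borrow one idea from the work of Zhao \cite{Zhao} on the self-dual abelian Higgs gradient flow. He takes the tension field as the unknown, in place of the distance to the moduli space. It obeys an equation of its own, whose linear part is coercive because finite energy forces the Higgs field to be large on most of space. The resulting estimates do not depend on where the solitons are. For monopoles with $\lambda=0$, related uses of the tension field go back to Taubes \cite{Tau} and Hassell \cite{Has}.

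We carry this idea away from self-duality in one step of the proof of Theorem \ref{thm:unique}, where we use the equation for $T$, in which the potential appears as a source, with a non-abelian version of Zhao's coercivity lemma. For Theorem \ref{thm:main} we use the tension of a rescaled Higgs field $(1-h)\Phi$, where $h$ is a potential for the long-range forces. Our choice of $h$ keeps only the nearest monopole, a device borrowed from the electrostatic inequality of Lieb-Yau \cite{LY}.

\subsection{Outline of the article}

The map $\Phi\mapsto-\Phi$ reverses the charge, so we take $k\ge0$. Section \ref{sec:prelim} fixes notation and lists the results we quote. In Section \ref{sec:charge} we reduce to configurations which solve the Higgs equation, and localise their charge. Section \ref{sec:self-dual} contains the identities for the tension field. In Section \ref{sec:isolated} we show that a unit charge at distance $\ell$ from all others carries the energy of a full monopole, up to an error much smaller than $1/\ell$. Theorem \ref{thm:main} is proved in Section \ref{sec:binding} and Theorem \ref{thm:unique} in Section \ref{sec:unique}. Appendix \ref{sec:app} supplies the existence and gluing arguments needed for Corollary \ref{cor:ground}.

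\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\subsubsection*{Fields}
Throughout, $0<\lambda\le\frac14$, and
\[
m:=\sqrt\lambda,\qquad P:=\bfD\Phi,\qquad w:=\tfrac12(1-|\Phi|^2),\qquad \delta:=I_\lambda(1)-4\pi\ge0 .
\]
Note that $\Phi\cdot P=-\nabla w$. We write $e$ for the energy density, $\cE(\Omega)$ for the energy in $\Omega\subseteq\R^3$, and
\[
\cD(\Omega):=\tfrac12\int_\Omega\bigl(|T|^2+\lambda w^2\bigr)\,dx
\]
for the \textit{deficit} in $\Omega$. Thus \eqref{eq:bog} reads $\cE=4\pi k+\cD(\R^3)$. Open balls are denoted $\Ba(x,r)$, with $\Ba_r=\Ba(0,r)$. We let $\chi_R=\chi_1(\cdot/R)$ be a standard radial cut-off, equal to one on $\Ba_R$ and supported in $\Ba_{2R}$.

\subsubsection*{Derivatives}
Repeated indices are summed. For an $\mathfrak{su}(2)$-valued $1$-form $a$ we set
\[
\dv a=\bfD_ja_j,\qquad(\curl a)_l=\epsilon_{ljk}\bfD_ja_k,\qquad[a,a]_l=\epsilon_{ljk}\,a_j\times a_k .
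\]
Then $\dv B=0$ and $\curl P=B\times\Phi$. In particular, the ordinary vector field $\Phi\cdot B$ has divergence $B\cdot P$.

\subsubsection*{Constants}
The constants implicit in $\lesssim$ and $O(\cdot)$ are absolute unless a subscript indicates otherwise. They never depend on $\lambda$ or $k$.

\subsection{Covariant identities and inequalities}

Kato's inequality $|\nabla|v||\le|\bfD v|$ gives the covariant Sobolev inequality $\|v\|_{L^6}\lesssim\|\bfD v\|_{L^2}$. For a pair $v=(a,\eta)$ consisting of a $1$-form and a $0$-form, define
\[
\|v\|_\cH^2:=\|\bfD v\|_{L^2}^2+\|\Phi\times v\|_{L^2}^2,\qquad
\cL_\pm v:=\bigl(\curl a\pm\Phi\times a-\bfD\eta,\ \dv a\pm\Phi\times\eta\bigr).
\]
The completion $\cH$ of $C_c^\infty$ consists of those $v\in L^6$ whose norm is finite. The operators $\cL_+$ and $\cL_-$ are formal adjoints of each other.

\begin{lemma}[Weitzenb\"ock identities]
For a smooth configuration and $v=(a,\eta)\in C_c^\infty$,
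\begin{align}
\|\curl a\|_{L^2}^2+\|\dv a\|_{L^2}^2&=\|\bfD a\|_{L^2}^2+\int B\cdot[a,a],\label{eq:weitz0}\\
\|\cL_\pm v\|_{L^2}^2&=\|v\|_\cH^2+\int(B\pm P)\cdot\bigl([a,a]+2a\times\eta\bigr).\label{eq:weitz}
\end{align}
\end{lemma}

\begin{proof}
The first identity follows by integrating by parts and using $[\bfD_j,\bfD_k]=F_{jk}\times$. For the second, expand the squares. The cross terms are computed from
\begin{gather*}
2\int\curl a\cdot(\Phi\times a)=\int P\cdot[a,a],\qquad-\int\curl a\cdot\bfD\eta=\int B\cdot(a\times\eta),\\
\int\dv a\cdot(\Phi\times\eta)-\int(\Phi\times a)\cdot\bfD\eta=\int P\cdot(a\times\eta).\qedhere
\end{gather*}
\end{proof}

\subsection{Quoted results}

The \textit{Prasad-Sommerfield monopole} $(A_0,\Phi_0)$ is the hedgehog with $K=r/\sinh r$ and $H=\coth r-1/r$. It has $T=0$ and charge one. We use the following classical facts.

\begin{theorem}\label{thm:quoted}
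\leavevmode
\begin{enumerate}
\item \textup{(\cite{Uhl}.)} A sequence of connections on $\R^3$ with curvature bounded in $L^2$ has a subsequence which converges weakly in $H^1_{\mathrm{loc}}$ after gauge transformations.
\item \textup{(\cite{Uhl}, \cite[Chapter V]{JT}.)} A finite-energy weak solution of \eqref{eq:YMH} is smooth in a suitable gauge. A sequence of solutions with $|\Phi|\le1$, bounded couplings and bounded energies has a subsequence which converges in $C^\infty_{\mathrm{loc}}$ after gauge transformations.
\item \textup{(\cite{JT,Gro,Hit,Don}.)} A smooth solution of $T=0$ with $P\in L^2$ and $w\in L^6$ has $\|P\|_{L^2}^2=4\pi k$ for an integer $k\ge0$. If $k=1$, it is gauge-equivalent to a translate of $(A_0,\Phi_0)$.
\item \textup{(\cite{Tau}; see also \cite[Chapter 3]{AH}.)} At $(A_0,\Phi_0)$, the operator $\cL_+:\cH\to L^2$ is Fredholm of real index $4$.
\end{enumerate}
\end{theorem}

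\section{Magnetic charge}\label{sec:charge}

By mollifying on a partition of unity, we can approximate a finite-energy configuration by smooth ones in such a way that $B$, $P$ and $w$ converge in $L^2(\R^3)$. We call a smooth finite-energy configuration \textit{relaxed} if it solves the second equation in \eqref{eq:YMH}, that is, $\dv P=-\lambda w\Phi$.

\begin{lemma}[Relaxation]\label{lem:relax}
For every smooth finite-energy configuration there is a relaxed one with the same charge and no greater energy.
\end{lemma}

\begin{proof}
Minimise $\cE[A,\Phi+\eta]$ over the space of $\eta\in L^6$ with $\bfD\eta\in L^2$. The functional is coercive and weakly lower semicontinuous, so there is a minimiser, and it is smooth by elliptic regularity. Since $C_c^\infty$ is dense in this space and $\dv B=0$, we have $\int B\cdot\bfD\eta=0$. Hence the charge is unchanged.
\end{proof}

Define the \textit{core} of a configuration and its \textit{normalised local deficit} by
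\[
S:=\{|\Phi|\le\tfrac34\}=\{w\ge\tfrac7{32}\},\qquad N(x):=m^{-1}\cD\bigl(\Ba(x,4/m)\bigr).
\]

\begin{lemma}[Properties of relaxed configurations]\label{lem:relaxed}
A relaxed configuration satisfies
\begin{equation}\label{eq:w}
(-\Delta+\lambda|\Phi|^2)\,w=|P|^2,\qquad|\Phi|\le1,
\end{equation}
and has compact core. Furthermore, for all $x\in\R^3$,
\begin{gather}
[w]_{C^{1/2}(\Ba(x,1))}^2\lesssim\|P\|_{L^6(\Ba(x,1))}^2\lesssim\bigl(1+\cE(\Ba(x,2))\bigr)^2\int_{\Ba(x,2)}\bigl(|\Phi\times B|^2+|P|^2+\lambda w^2\bigr),\label{eq:local}\\
\cE\bigl(\Ba(x,3/m)\bigr)\lesssim N(x)^{1/2}+mN(x).\label{eq:energy-deficit}
\end{gather}
\end{lemma}

\begin{proof}
The equation for $w$ follows by taking the divergence of $\Phi\cdot P=-\nabla w$. It shows that $\max(-w,0)$ is subharmonic. This function lies in $L^2$, so it vanishes.

The first bound in \eqref{eq:local} is Morrey's inequality. For the second, apply \eqref{eq:weitz0} to $a=\chi_1(\cdot-x)P$. Use $\curl P=B\times\Phi$ and $\dv P=-\lambda w\Phi$ on the left, and absorb the cubic term by means of
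\[
\int|B||a|^2\lesssim\|B\|_{L^2(\Ba(x,2))}\|a\|_{L^2}^{1/2}\|\bfD a\|_{L^2}^{3/2}.
\]
In particular $w\in L^2$ is uniformly continuous, so it tends to zero at infinity and $S$ is compact.

Finally, test \eqref{eq:w} against a cut-off at scale $1/m$ and move the Laplacian onto the cut-off. This gives
\[
\int_{\Ba(x,3/m)}|P|^2\lesssim m^2\int_{\Ba(x,4/m)}w\lesssim N(x)^{1/2}.
\]
Since $B=P+T$, we obtain \eqref{eq:energy-deficit}.
\end{proof}

Away from the core, put $n=\Phi/|\Phi|$ and define 't Hooft's abelian magnetic field \cite{tH},
\[
f:=n\cdot B-\omega,\qquad\omega_l:=\tfrac12\epsilon_{ljk}\,n\cdot(\bfD_jn\times\bfD_kn).
\]
As a $2$-form, $f$ equals $d(n\cdot A)$ minus the pull-back by $n$ of the area form of $\mathbb S^2$. Hence $f$ is divergence-free, and its flux through a closed surface lies in $4\pi\Z$. Moreover,
\begin{equation}\label{eq:f-error}
|\omega|\lesssim|P|^2,\qquad|\Phi\cdot B-f|\lesssim w|B|+|P|^2 .
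\end{equation}

\begin{lemma}[Localisation of charge]\label{lem:flux}
Consider a smooth finite-energy configuration with $|\Phi|\le1$ and compact core. To each relatively open and closed subset $S'\subseteq S$ one can assign an integer $d(S')$, additively in $S'$, with the following properties.
\begin{enumerate}
\item If $\chi$ is Lipschitz, compactly supported, equal to $1$ near $S'$ and equal to $0$ near $S\setminus S'$, then
\begin{equation}\label{eq:flux}
\int\chi\,B\cdot P=4\pi d(S')+O\Bigl(\int|\nabla\chi|\bigl(w|B|+|P|^2\bigr)\Bigr).
\end{equation}
\item The charge of the configuration is $d(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $4\pi d(S')=-\int\nabla\chi\cdot f$. This does not depend on $\chi$, because $f$ is divergence-free. For smooth $\chi$ it is the outward flux of $f$ through a regular level surface, so $d(S')\in\Z$. Since $\int\chi B\cdot P=-\int\nabla\chi\cdot(\Phi\cdot B)$, the first claim follows from \eqref{eq:f-error}. For the second, take $\chi=\chi_R$ and let $R\to\infty$.
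\end{proof}

By approximation and relaxation, this also recovers the integrality of the charge \cite{Gro}.

\section{Self-dual structure}\label{sec:self-dual}

For $\lambda>0$ the tension of a monopole does not vanish. At distances beyond $1/m$ the field $P$ has died out, while $B$ is still a Coulomb field. To subtract this contribution we use $T+\bfD(h\Phi)$, which is the tension of $(A,(1-h)\Phi)$.

We call $h\in L^6\cap H^2_{\mathrm{loc}}$ a \textit{shift} if $0\le h\le\frac12$ and $\nabla h,\Delta h\in L^2$. For a shift $h$, define the non-negative densities
\begin{align*}
q_h&:=\tfrac12|\nabla h|^2+\tfrac12\bigl(m^{-1}\Delta h\bigr)^2,\\
g_h&:=\tfrac12\bigl|T+\bfD(h\Phi)\bigr|^2+\tfrac12\bigl((1-h)mw+m^{-1}\Delta h\bigr)^2+\bigl(h-\tfrac12h^2\bigr)\bigl(|P|^2+\lambda w^2\bigr).
\end{align*}

\begin{proposition}[Shifted Bogomolny identity]\label{prop:shift}
For a relaxed configuration and a shift $h$,
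\begin{equation}\label{eq:shift-pointwise}
g_h=e+q_h-\dv\bigl((1-h)(\Phi\cdot B-w\nabla h)\bigr),
\end{equation}
and consequently
\begin{equation}\label{eq:shift}
\cE[A,\Phi]=4\pi k+\int g_h-\int q_h .
\end{equation}
We also have the pointwise bound
\begin{equation}\label{eq:shift-controls}
|T|^2+\lambda w^2\lesssim g_h+q_h .
\end{equation}
\end{proposition}

\begin{proof}
From $\dv B=0$ and $\Phi\cdot P=-\nabla w$ we obtain
\begin{align*}
T\cdot\bfD(h\Phi)&=\dv(h\,\Phi\cdot B)-h|P|^2+\nabla h\cdot\nabla w,\\
\tfrac12|\bfD(h\Phi)|^2&=\tfrac12h^2|P|^2-h\nabla h\cdot\nabla w+\bigl(\tfrac12-w\bigr)|\nabla h|^2 .
\end{align*}
Expanding the squares in $g_h$ therefore gives
\[
g_h=\tfrac12\bigl(|T|^2+\lambda w^2\bigr)+q_h+\dv\bigl(h\,\Phi\cdot B+(1-h)w\nabla h\bigr).
\]
This is \eqref{eq:shift-pointwise}, since $e=\frac12(|T|^2+\lambda w^2)+\dv(\Phi\cdot B)$. The vector field in the last display lies in $L^{3/2}+L^1$, so its divergence has integral zero, which proves \eqref{eq:shift}. The bound \eqref{eq:shift-controls} is the triangle inequality.
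\end{proof}

The shift suited to a single monopole is the difference of the Coulomb and Yukawa potentials,
\begin{equation}\label{eq:h0}
h_0:=\frac{1-e^{-mr}}r,\qquad\Delta h_0=-\lambda\frac{e^{-mr}}r,\qquad\int|\nabla h_0|^2=\int\bigl(m^{-1}\Delta h_0\bigr)^2=\int q_{h_0}=2\pi m .
\end{equation}

\begin{lemma}[Upper bound in charge one]\label{lem:upper}
We have $\delta\le2\pi m+O(m^{3/2})$.
\end{lemma}

\begin{proof}
The configuration $(A_0,(1+h_0)\Phi_0)$ has charge one and tension $-\bfD(h_0\Phi_0)$. As $0\le h_0\le m$, this gives $\|T\|_{L^2}\le(2\pi m)^{1/2}+O(m)$. With $H=\coth r-1/r$,
\[
1-|\Phi|=\frac{e^{-mr}}r-(\coth r-1)+h_0(1-H).
\]
The last two terms are $O(1)$ in $L^2$, and $|w|\le(1+m)\bigl|1-|\Phi|\bigr|$. Hence $m\|w\|_{L^2}\le(2\pi m)^{1/2}+O(m)$ as well.
\end{proof}

At a critical point, the tension field solves a first-order system whose only source is the potential.

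\begin{proposition}[Equation for the tension field]
Every smooth solution of \eqref{eq:YMH} satisfies
\begin{equation}\label{eq:tension}
\cL_-(T,0)=(0,\lambda w\Phi).
\end{equation}
\end{proposition}

\begin{proof}
Subtract $\curl P=B\times\Phi$ from $\curl B=-\Phi\times P$, and $\dv P=-\lambda w\Phi$ from $\dv B=0$.
\end{proof}

\section{Energy of an isolated monopole}\label{sec:isolated}

In this section $(A,\Phi)$ is relaxed. We measure its distance from a Dirac monopole at the origin by the \textit{excess density}
\[
\fx:=|\beta|^2+|P|^2+\lambda w^2,\qquad\beta_j:=B_j-r^{-2}\hat x_j\,\Phi .
\]
We first extend the restriction of $(A,\Phi)$ to $\Ba_R$ to all of space, at a cost close to the Coulomb energy $2\pi/R$ of the exterior.

\begin{lemma}[Extension]\label{lem:extension}
Let $\rho\ge1/m$ and $R\ge4\rho$. Suppose that the annulus $\{\rho/2<r<2R\}$ does not meet $S$, and that $f$ has flux $4\pi$ through its spheres. Let $\Xi$ be the integral of $\fx$ over this annulus. If $\Xi$ and $1/\rho$ are smaller than an absolute constant, then
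\[
I_\lambda(1)\le\cE(\Ba_R)+\frac{2\pi}R+C\,\frac\rho R\,\Xi+C\int_{R<r<R+3}\fx .
\]
\end{lemma}

\begin{proof}
We stretch $\Ba_R$ onto $\R^3$ and damp the massive fields to compensate for the gain in volume.

\textit{Step 1: the stretching map.} Choose a smooth function $\kappa$ on $[0,R]$, equal to $1$ on $[0,\rho]$, with
\[
1\le\kappa\le1+C\rho/R,\qquad\int_\rho^R(\kappa-1)\,r^{-2}\,dr=1/R .
\]
Put $t(r):=r\int_r^R\kappa(s)s^{-2}\,ds$ for $r\le R$, and $t:=0$ for $r\ge R$. Then $t=1$ for $r\le\rho$, and $1-r/R\le t\le1$. Also $t'=(t-\kappa)/r=O(1/R)$ for $r<R$. The map $\Psi(x)=x/t(|x|)$ is a diffeomorphism from $\Ba_R$ onto $\R^3$. It stretches by $\kappa t^{-2}$ radially and by $t^{-1}$ tangentially. Therefore, if $(A',\Phi')$ is a configuration on $\Ba_R$, its push-forward by $\Psi$ has energy at most
\begin{equation}\label{eq:pushed}
\tfrac12\int_{\Ba_R}\kappa\Bigl(|B'|^2+|P'_{\mathrm{rad}}|^2+t^{-2}|P'_{\mathrm{tan}}|^2+t^{-4}\lambda w'^2\Bigr)\,dx .
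\end{equation}

\textit{Step 2: damping.} Let $\varphi=t^6$, $u=1-|\Phi|$ and $W=n\times\bfD n$. Leave the configuration unchanged on $\Ba_\rho$. For $\rho\le r<R$, where $0\le u\le\frac14$, set
\[
A'=A-(1-\varphi)W,\qquad\Phi'=(1-\varphi u)\,n .
\]
The connection $A-W$ makes $n$ parallel and has magnetic field $fn$. Writing $B^\perp$ for the part of $B$ orthogonal to $n$, we find
\begin{align*}
B'_l&=\bigl(n\cdot B_l-(1-\varphi^2)\omega_l\bigr)n+\varphi B_l^\perp+\epsilon_{ljk}\,\partial_j\varphi\,W_k,\\
P'&=-n\nabla(\varphi u)+(1-\varphi u)\varphi\,\bfD n .
\end{align*}
In particular $f'=f$. Now
\[
\frac{2-\varphi u}{2-u}\le\frac{1-\varphi u}{1-u}\le1+\tfrac13(1-\varphi)\le\varphi^{-1/3}=t^{-2},
\]
so that
\[
w'\le t^4w,\qquad|P'_{\mathrm{tan}}|\le t^4|P_{\mathrm{tan}}|,\qquad|P'_{\mathrm{rad}}|\le t^4|P_{\mathrm{rad}}|+Cw/R .
\]
Set $\fm:=|B^\perp|^2+|P|^2+\lambda w^2$. Then $\fm\le\fx$ and $2e=|n\cdot B|^2+\fm$. For $\rho\le r<R$, the bracket in \eqref{eq:pushed} is at most
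\[
|n\cdot B|^2+t\,\fm+C(1-t)\bigl(|B||P|^2+|P|^4\bigr)+C(mR)^{-1}\fm .
\]
The push-forward is thus a smooth finite-energy configuration, and it has charge one by Lemma \ref{lem:flux}. Since $1/m\le\rho$, we conclude that
\begin{equation}\label{eq:ext}
\begin{split}
I_\lambda(1)-\cE(\Ba_R)\le C\frac\rho R\,\Xi&+\tfrac12\int_{\rho<r<R}(\kappa-1)|n\cdot B|^2\\
&+\int_{\rho<r<R}(1-t)\Bigl(C|B||P|^2+C|P|^4-\tfrac12\fm\Bigr).
\end{split}
\end{equation}

\textit{Step 3: the two integrals.} Write $n\cdot B=r^{-2}\hat x+b$, so that $|b|^2\lesssim\fx$. Because $f$ has flux $4\pi$, the fields $b$ and $\omega$ have the same flux through each sphere. Hence the first integral term in \eqref{eq:ext} equals
\[
\tfrac12\int_{\rho<r<R}(\kappa-1)\bigl(r^{-4}+2r^{-2}\hat x\cdot\omega+|b|^2\bigr)=\frac{2\pi}R+O\Bigl(\frac\rho R\,\Xi\Bigr).
\]
If $\Ba(x,1)$ meets $\{\rho<r<R\}$, then $\cE(\Ba(x,2))\lesssim\Xi+\rho^{-4}$, and \eqref{eq:local} gives
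\[
\int_{\Ba(x,1)}\bigl(|B||P|^2+|P|^4\bigr)\lesssim(\Xi+\rho^{-4})^{1/2}\int_{\Ba(x,2)}\fm .
\]
The function $t$ varies by $O(1/R)$ on each such ball. Summing over a cover with bounded overlap,
\[
\int_{\rho<r<R}(1-t)\bigl(|B||P|^2+|P|^4\bigr)\lesssim(\Xi+\rho^{-4})^{1/2}\int_{\rho-3<r<R+3}\bigl(1-t+R^{-1}\bigr)\fm .
\]
The prefactor is small, so the contribution of $(1-t)\fm$ on $\{r<R\}$ is absorbed by the negative term in \eqref{eq:ext}. What remains is $O(\Xi/R)+O(\int_{R<r<R+3}\fx)$.
\end{proof}

By \eqref{eq:shift} and \eqref{eq:h0}, every relaxed configuration of charge one has $\int g_{h_0}\ge\delta+2\pi m$. The next proposition is a local form of this inequality.

\begin{proposition}[Isolated monopoles]\label{prop:isolated}
For every $\varepsilon>0$ there are $\theta>0$ and $L_0>1$ with the following property. Let $m\le\theta$ and $\ell\ge L_0/m$. Suppose that $S\cap\Ba_\ell$ lies in $\Ba_{1/m}$, that $d(S\cap\Ba_\ell)=1$, and that $\int_{\Ba_{1/m}}g_{h_0}\ge(4\pi-\theta)m$. Then
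\[
\int_{\Ba_\ell}g_{h_0}\ge\delta+2\pi m-\varepsilon/\ell .
\]
\end{proposition}

\begin{proof}
Write $g=g_{h_0}$. We may assume that $\int_{\Ba_\ell}g\le\delta+2\pi m$. Then Lemma \ref{lem:upper} gives
\[
\int_{1/m<r<\ell}g\lesssim\theta^{1/2}m .
\]
Let $\rho=\Lambda/m$, where $\Lambda\ge4$ is chosen below and $L_0\ge32\Lambda$.

\textit{Step 1: the excess is small.} Put $y=m^{-1}r^{-3}$. For $r\ge1/m$ we have
\[
|\nabla h_0+r^{-2}\hat x|+m^{-1}|\Delta h_0|\lesssim y,\qquad h_0\gtrsim1/r .
\]
The definition of $g$ then shows that
\begin{equation}\label{eq:g-controls}
\bigl|\beta-(1-h_0)P\bigr|+mw\lesssim g^{1/2}+y,\qquad r^{-1}|P|^2\lesssim g .
\end{equation}
Take a cut-off $\chi$ supported in $\{\rho/4<r<\ell\}$, equal to one on $\{\rho/2\le r\le\ell/2\}$, with $|\nabla\chi|\lesssim1/r$. We have $B\cdot P=\beta\cdot P-r^{-2}\hat x\cdot\nabla w$, and $r^{-2}\hat x$ is divergence-free. Applying \eqref{eq:flux} to $\chi^2$, with $S'=\emptyset$, therefore yields
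\[
\int\chi^2\,\beta\cdot P\lesssim\int\frac\chi r\bigl(w|\beta|+r^{-2}w+|P|^2\bigr).
\]
Insert \eqref{eq:g-controls}, noting that $w/r\le mw$ and $w/r^3=mw\,y$. We obtain
\[
\int\chi^2|P|^2\lesssim\int\chi|P|\,(g^{1/2}+y)+\int_{\rho/4<r<\ell}(g+y^2).
\]
By Cauchy-Schwarz and another use of \eqref{eq:g-controls},
\begin{equation}\label{eq:excess}
\Xi_0:=\int_{\rho/2<r<\ell/2}\fx\lesssim\int_{\rho/4<r<\ell}(g+y^2)\lesssim\bigl(\theta^{1/2}+\Lambda^{-3}\bigr)m .
\end{equation}

\textit{Step 2: comparison.} Let $\ell/8\le R\le\ell/4$, and integrate \eqref{eq:shift-pointwise} over $\Ba_R$. We have
\[
\int_{\Ba_R}q_{h_0}=2\pi m-\frac{2\pi}R+O\Bigl(\frac1{mR^2}\Bigr),\qquad h_0(R)=\frac1R+O\Bigl(\frac1{mR^2}\Bigr).
\]
On $\partial\Ba_R$, the bound \eqref{eq:f-error} gives $\Phi\cdot B-w\nabla h_0=f+O\bigl(m^{-1}(\fx+R^{-4})\bigr)$, and $f$ has flux $4\pi$. Hence
\[
\int_{\Ba_R}g=\cE(\Ba_R)+\frac{2\pi}R-4\pi+2\pi m+O\Bigl(\frac1{mR^2}+\frac1m\int_{\partial\Ba_R}\fx\Bigr).
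\]
For small $\theta$, Lemma \ref{lem:extension} applies with $\Xi\le\Xi_0$. We insert it, average over $R$, and use $g\ge0$ and \eqref{eq:excess}:
\[
\int_{\Ba_\ell}g\ge\delta+2\pi m-\frac C\ell\Bigl(\rho\,\Xi_0+\frac1{m\ell}\Bigr)\ge\delta+2\pi m-\frac C\ell\Bigl(\Lambda\theta^{1/2}+\Lambda^{-2}+L_0^{-1}\Bigr).
\]
Choose $\Lambda$ large, and then $\theta$ small and $L_0$ large.
\end{proof}

\section{Absence of binding}\label{sec:binding}

We apply \eqref{eq:shift} with a shift adapted to the positions of the monopoles. The repulsion appears as a saving in $\int q_h$.

\subsection{Choice of the shift}

For a finite set $Z\subseteq\R^3$ and $z\in Z$, put
\[
h_z:=h_0(\cdot-z),\qquad\ell_z:=\max\bigl(1/m,\ \dist(z,Z\setminus\{z\})\bigr),
\]
with $\ell_z=\infty$ if $Z=\{z\}$.

\begin{lemma}[Nearest-point potential]\label{lem:potential}
Let $Z$ be finite and non-empty, with at most $\nu$ points in each ball of radius $1/m$, and let $\nu^{1/2}m$ be sufficiently small. Then there is a shift $h$ such that $h\ge h_z$ for all $z\in Z$, and
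\begin{equation}\label{eq:gain}
\int q_h\le\sum_{z\in Z}\Bigl(2\pi m-\frac{c_0}{\ell_z}\Bigr),\qquad\sup_x\int_{\Ba(x,1/m)}q_h\lesssim\nu m,
\end{equation}
where $c_0>0$ is absolute. If $4/m\le\ell_z<\infty$, then $\psi=h-h_z$ satisfies
\begin{equation}\label{eq:psi}
|\psi|+m^{-1}|\nabla\psi|+m^{-2}|\Delta\psi|\lesssim\nu^{1/2}m\,e^{-m\ell_z/8}\qquad\text{on }\Ba(z,\ell_z/4).
\end{equation}
\end{lemma}

\begin{proof}
Let $V_z=|\cdot-z|^{-1}$ and $V=\max_{z\in Z}V_z$. Let $Y=\lambda e^{-mr}/(4\pi r)$ be the kernel of $\lambda(\lambda-\Delta)^{-1}$, and set
\[
h:=Y*V .
\]
Since $h_z=Y*V_z$, we have $h\ge h_z$. On every ball of radius $1/m$ we have $\int V^2\lesssim\nu/m$. This gives $h\lesssim\nu^{1/2}m$. It also gives the second bound in \eqref{eq:gain}, because $\|Y\|_{L^1}=1$, $\|\nabla Y\|_{L^1}\lesssim m$ and $\Delta h=\lambda(h-V)$. As $V-(1+r^2)^{-1/2}\in L^2$, the function $h$ is a shift. The bound \eqref{eq:psi} follows from the exponential decay of $Y$, since $V-V_z$ vanishes on $\Ba(z,\ell_z/2)$.

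It remains to estimate $\int q_h$. By Plancherel's theorem, and then by symmetry in $x$ and $x'$,
\[
2\int q_h=\frac1{(2\pi)^3}\int\frac{\lambda|\xi|^2}{\lambda+|\xi|^2}|\hat V|^2\,d\xi=\lambda\iint Y(x-x')\bigl(V(x)-V(x')\bigr)_+^2\,dx'\,dx .
\]
Let $\Omega_z$ be the Voronoi cell of $z$. For $x\in\Omega_z$ we have $V(x)-V(x')\le V_z(x)-V_z(x')$. Therefore
\[
2\int q_h\le\sum_{z\in Z}\int_{\Omega_z}\Gamma(x-z)\,dx,\qquad\Gamma(x):=\lambda\int Y(p)\Bigl(\frac1{|x|}-\frac1{|x+p|}\Bigr)_+^2dp .
\]
Equality holds for a single point, so $\int\Gamma=4\pi m$ by \eqref{eq:h0}. Restricting to $\frac12\le m|p|\le1$ and $p\cdot\hat x\ge|p|/2$ shows that $\Gamma(x)\gtrsim|x|^{-4}$ for $|x|\ge1/m$. The cell $\Omega_z$ omits a half-space at distance $\ell_z$ from $z$, and the integral of $\Gamma(\cdot-z)$ over this half-space is $\gtrsim1/\ell_z$.
\end{proof}

\subsection{Decomposition of the core}

Fix a relaxed configuration and a large constant $M$. In the rest of this section $m$ is small depending on $M$, and $o(1)$ denotes a quantity which tends to zero with $m$ at a rate depending only on $M$.

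A point $x$ is \textit{calm} if $N(x)\le M$, and \textit{wild} otherwise. A \textit{cluster} is a connected component $C$ of $\{\dist(\cdot,S)<m^{-1/2}\}$. There are finitely many clusters, and their charges $d_C:=d(S\cap C)$ add up to $k$. A cluster is \textit{tame} if $S\cap C$ contains a calm point. In that case we choose one such point $x_C$ as its \textit{centre}.

Define $\chi_C$ to be zero outside $C$. Inside $C$, let it equal $1$ where $\dist(\cdot,S)\le m^{-1/4}$, and let it decrease to $0$ linearly in $\log\dist(\cdot,S)$ as the distance increases to $m^{-1/2}$.

\begin{lemma}[Tame clusters]\label{lem:tame}
A tame cluster has diameter $O_M(m^{-1/2})$ and charge $d_C\ge1$. It satisfies
\begin{equation}\label{eq:tame}
\int|\nabla\chi_C|\bigl(w|B|+|P|^2\bigr)=o(1),\qquad\int\chi_C|P|^2=4\pi d_C+o(1).
\end{equation}
The tame clusters whose centres lie in a given ball of radius $1/m$ have total charge $O(M^{1/2})$.
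\end{lemma}

\begin{proof}
On $\Ba(x_C,3/m)$, the bound \eqref{eq:energy-deficit} and the Sobolev inequality give
\[
\cE\lesssim M^{1/2},\qquad\|T\|_{L^2}^2\lesssim Mm,\qquad\|w\|_{L^6}\lesssim\|\nabla w\|_{L^2}+m\|w\|_{L^2}\lesssim_M1 .
\]
By \eqref{eq:local}, we have $w\ge\frac18$ on a ball of radius $c_M>0$ about each point of $S\cap\Ba(x_C,2/m)$. In view of the $L^6$-bound, this set is covered by $O_M(1)$ balls of radius $2$. The bound on the diameter follows, and so do the estimates
\[
\|\nabla\chi_C\|_{L^3}^3\lesssim_M|\log m|^{-2},\qquad\|\nabla\chi_C\|_{L^\infty}\lesssim m^{1/4}.
\]
H\"older's inequality now gives the first claim in \eqref{eq:tame}. The second follows from \eqref{eq:flux} and $B\cdot P=|P|^2+T\cdot P$.

The $L^6$-bound also provides a radius $R_M$ such that the mean of $w$ over $\Ba(x_C,R_M)$ is at most $\frac1{16}$. Since $w\ge\frac18$ on $\Ba(x_C,c_M)$, Poincar\'e's inequality gives
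\[
\int\chi_C|P|^2\ge\int_{\Ba(x_C,R_M)}|\nabla w|^2\gtrsim_M1 .
\]
Thus the integer $d_C$ is positive. Finally, if a ball of radius $1/m$ contains $x_C$, then all tame clusters centred in that ball lie in $\Ba(x_C,3/m)$. The last claim follows from \eqref{eq:tame} and the energy bound there.
\end{proof}

On a tame cluster we have $h_{x_C}\ge(1-o(1))m$. Keeping only the last term of $g_h$, we deduce that
\begin{equation}\label{eq:cluster-lower}
\int_Cg_h\ge(4\pi-o(1))\,m\,d_C\qquad\text{for every shift }h\ge h_{x_C}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

It suffices to prove the strict inequality for relaxed configurations with $k\ge2$. Indeed, approximation and Lemma \ref{lem:relax} then give $I_\lambda(k)\ge kI_\lambda(1)$. A configuration of energy exactly $kI_\lambda(1)$ would be a minimiser, hence relaxed in a suitable gauge by Theorem \ref{thm:quoted}(2), which is impossible.

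The set of wild points is bounded. Let $Z_{\mathrm w}$ be a maximal $(1/m)$-separated subset of it, so that every wild point lies within $1/m$ of $Z_{\mathrm w}$. Let $Z$ be the union of $Z_{\mathrm w}$ and the set of centres of tame clusters. It is non-empty because $S$ is non-empty. By Lemma \ref{lem:tame}, we can apply Lemma \ref{lem:potential} to $Z$ with $\nu\lesssim M^{1/2}$. Let $h$ be the resulting shift, and let $k_{\mathrm w}$ be the total charge of the clusters which are not tame. By \eqref{eq:shift} and \eqref{eq:gain},
\begin{equation}\label{eq:budget}
\cE-kI_\lambda(1)\ge\int g_h-2\pi m\,\#Z_{\mathrm w}-\delta|k_{\mathrm w}|-\sum_{C\text{ tame}}\Bigl(2\pi m+\delta d_C-\frac{c_0}{\ell_C}\Bigr),
\end{equation}
where $\ell_C:=\ell_{x_C}$. We show that the subtracted terms are strictly dominated by integrals of $g_h\ge0$ over disjoint regions.

\textit{Step 1: the wild region.} Let $\Omega=\bigcup_{z\in Z_{\mathrm w}}\Ba(z,4/m)$. For $z\in Z_{\mathrm w}$, the bounds \eqref{eq:shift-controls} and \eqref{eq:gain} give
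\[
mN(z)\lesssim\int_{\Ba(z,4/m)}g_h+M^{1/2}m .
\]
Since $N(z)>M$ and these balls have bounded overlap, for large $M$ we obtain
\begin{equation}\label{eq:wild-lower}
\int_\Omega g_h\gtrsim m\sum_{z\in Z_{\mathrm w}}N(z).
\end{equation}

By Lemma \ref{lem:tame}, the tame clusters which meet $\Omega$ have total charge, and hence number, $O(M^{1/2}\#Z_{\mathrm w})$. To bound $k_{\mathrm w}$, choose a cut-off $\zeta$ which equals one within distance $3/(2m)$ of $Z_{\mathrm w}$, vanishes beyond distance $2/m$, and has $|\nabla\zeta|\lesssim m$. Apply \eqref{eq:flux} to
\[
\chi=\zeta\Bigl(1-\sum_{C\text{ tame}}\chi_C\Bigr).
\]
The left-hand side, and the part of the error involving $\nabla\zeta$, are bounded by the energy in the support of $\zeta$. By \eqref{eq:tame}, each tame cluster meeting this support contributes $o(1)$ to the error. Using \eqref{eq:energy-deficit}, we find
\[
\#Z_{\mathrm w}+|k_{\mathrm w}|+\sum_{\substack{C\text{ tame}\\C\cap\Omega\ne\emptyset}}d_C\lesssim\sum_{z\in Z_{\mathrm w}}\bigl(N(z)^{1/2}+mN(z)\bigr)\le\bigl(M^{-1/2}+m\bigr)\sum_{z\in Z_{\mathrm w}}N(z).
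\]
Recall that $\delta\lesssim m$. We now fix $M$ to be a large absolute constant. Comparison with \eqref{eq:wild-lower} shows that, for small $m$,
\begin{equation}\label{eq:wild}
\int_\Omega g_h\ge2\pi m\,\#Z_{\mathrm w}+\delta|k_{\mathrm w}|+\sum_{\substack{C\text{ tame}\\C\cap\Omega\ne\emptyset}}(2\pi m+\delta d_C),
\end{equation}
with strict inequality if $Z_{\mathrm w}\ne\emptyset$.

\textit{Step 2: isolated unit charges.} Let $L\ge8$ be a constant to be fixed. Call a tame cluster \textit{isolated} if $d_C=1$ and $\ell_C\ge L/m$. For such a cluster $\ell_C<\infty$, since otherwise it would be the only cluster and $k$ would equal one. The balls $\Ba_C:=\Ba(x_C,\ell_C/4)$ of the isolated clusters are disjoint from each other, from $\Omega$, and from all other clusters. They consist of calm points. Covering $\Ba_C$ by balls of radius $1/m$, we get
\[
\cD(\Ba_C)\lesssim m(m\ell_C)^3,\qquad\cE(\Ba_C)\lesssim(m\ell_C)^3 .
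\]
Hence the two expressions which are squared in $g_{h_{x_C}}$ have $L^2(\Ba_C)$-norm $O(m^{1/2}(m\ell_C)^{3/2})$. By \eqref{eq:psi}, replacing $h_{x_C}$ with $h$ changes them by at most a constant times this amount times $e^{-m\ell_C/8}$. The third term changes by $O(|\psi|e)$. Thus
\[
\int_{\Ba_C}\bigl|g_h-g_{h_{x_C}}\bigr|\lesssim m(m\ell_C)^3e^{-m\ell_C/8}.
\]
For large $L$, the left-hand side is at most $c_0/(4\ell_C)$. Apply Proposition \ref{prop:isolated} about $x_C$, with $\ell=\ell_C/4$ and $\varepsilon=c_0/16$. Its hypotheses hold by \eqref{eq:cluster-lower} if $L\ge4L_0$ and $m$ is small. This fixes $L$ as an absolute constant, and gives
\begin{equation}\label{eq:good}
\int_{\Ba_C}g_h\ge2\pi m+\delta-\frac{c_0}{2\ell_C}>2\pi m+\delta d_C-\frac{c_0}{\ell_C}.
\end{equation}

\textit{Step 3: the remaining clusters.} Let $C$ be tame, not isolated, and disjoint from $\Omega$. By \eqref{eq:cluster-lower} and Lemma \ref{lem:upper},
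\begin{equation}\label{eq:rest}
\int_Cg_h-\Bigl(2\pi m+\delta d_C-\frac{c_0}{\ell_C}\Bigr)\ge2\pi m(d_C-1)+\frac{c_0}{\ell_C}-o(1)\,m\,d_C .
\end{equation}
Either $d_C\ge2$, or $d_C=1$ and $c_0/\ell_C\ge c_0m/L$. In both cases the right-hand side is positive for small $m$.

Adding \eqref{eq:wild}, \eqref{eq:good} and \eqref{eq:rest}, we see that the right-hand side of \eqref{eq:budget} is positive. Every smallness condition on $m$ involved only absolute constants, so the theorem is proved. \qed

\section{Uniqueness in charge one}\label{sec:unique}

In this section, a \textit{low-energy solution} is a smooth solution of \eqref{eq:YMH} of charge one with $\cE\le4\pi+\epsilon_*$, where $\epsilon_*\le1$ is a small absolute constant. Such a solution is relaxed. By the Sobolev inequality, $|S|\lesssim\|w\|_{L^6}^6\lesssim1$. Testing \eqref{eq:w} against $\chi_R$ and letting $R\to\infty$ gives $\lambda\int|\Phi|^2w=\int|P|^2$. Hence $\lambda\|w\|_{L^1}\lesssim1$, and since $0\le w\le\frac12$,
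\begin{equation}\label{eq:w-Lp}
\lambda\|w\|_{L^p}\lesssim\lambda^{1-1/p},\qquad1\le p<\infty .
\end{equation}

\subsection{Decay of the tension field}

The following is the counterpart of the coercivity lemma in \cite{Zhao}. The mass term in the $\cH$-norm controls only the components orthogonal to $\Phi$. However, every commutator contains such a component.

\begin{lemma}[Coercivity]\label{lem:coercive}
At a low-energy solution, any two $\mathfrak{su}(2)$-valued functions $v_1,v_2\in C_c^\infty$ satisfy
\[
\|v_1\times v_2\|_{L^p}\lesssim\|v_1\|_\cH\|v_2\|_\cH,\qquad\tfrac32\le p\le3 .
\]
\end{lemma}

\begin{proof}
The case $p=3$ is the Sobolev inequality. The case $p=\frac32$ follows from $|S|\lesssim1$ and
\begin{equation}\label{eq:commutator}
|v_1\times v_2|\lesssim|\Phi\times v_1||v_2|+|v_1||\Phi\times v_2|+1_S|v_1||v_2| .
\end{equation}
The remaining cases follow by interpolation.
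\end{proof}

\begin{proposition}[Decay of the tension field]\label{prop:tension}
If $\epsilon_*$ is small enough, every low-energy solution satisfies $\|T\|_{L^6}\lesssim\lambda^{1/2}$, and hence $\|T\|_{L^3}\lesssim\lambda^{1/4}$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:weitz} for $\cL_-$ to $(\chi_RT,0)$. By \eqref{eq:tension} and Lemma \ref{lem:coercive},
\[
\|\chi_RT\|_\cH^2\lesssim\lambda^2\|w\|_{L^2}^2+R^{-2}\|T\|_{L^2}^2+\|T\|_{L^2}\|\chi_RT\|_\cH^2 .
\]
Since $\|T\|_{L^2}^2+\lambda\|w\|_{L^2}^2\le2\epsilon_*$, we can absorb the last term and let $R\to\infty$.
\end{proof}

This fixes $\epsilon_*$. We call a solution \textit{centred} if $0\in S$ and $\int_{\Ba_1}x\,w\,dx=0$.

\begin{lemma}[Compactness]\label{lem:compact}
For small $\lambda$, every low-energy solution has a centred translate. A sequence of centred low-energy solutions with $\lambda_j\to0$ has a subsequence which converges to $(A_0,\Phi_0)$ in $C^\infty_{\mathrm{loc}}$ after gauge transformations. Along this subsequence,
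\begin{equation}\label{eq:tails}
\lim_{R\to\infty}\limsup_{j\to\infty}\sup_{|x|>R}\bigl(|P_j|+w_j\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider any sequence of low-energy solutions with $\lambda_j\to0$. By Theorem \ref{thm:quoted}(2) and Proposition \ref{prop:tension}, any sequence of their translates subconverges to a solution of $T=0$ with $w\in L^6$ and $\|P\|_{L^2}^2\le4\pi+1$. By Theorem \ref{thm:quoted}(3), either $P$ and $w$ vanish in the limit, or the limit is a translate of $(A_0,\Phi_0)$. The cores are non-empty, and translating a point of the core to the origin produces the second alternative. If \eqref{eq:tails} then failed, there would be a second such limit, infinitely far from the first. This would require energy at least $8\pi$.

For $(A_0,\Phi_0)$ the function $w$ is radial with $w'<0$. So the map $z\mapsto\int_{\Ba_1}x\,w(x+z)\,dx$ vanishes only at $z=0$, and this zero is non-degenerate. The non-degeneracy gives centred translates for small $\lambda$. The uniqueness of the zero identifies the limit of a centred sequence.
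\end{proof}

In particular, for a centred low-energy solution with small $\lambda$, the $3\times3$ matrix $P(0)$ has negative determinant. This is because it equals $-\frac13\mathrm{Id}$ for $(A_0,\Phi_0)$.

\subsection{The second variation}

Under $(A,\Phi)\mapsto(A,\Phi)+v$, with $v=(a,\eta)$, the pair $(T,mw)$ becomes $(T,mw)+\mathcal T_1v+\mathcal T_2(v)$, where
\[
\mathcal T_1v=\bigl(\curl a+\Phi\times a-\bfD\eta,\ -m\,\Phi\cdot\eta\bigr),\qquad
\mathcal T_2(v)=\bigl(\tfrac12[a,a]-a\times\eta,\ -\tfrac12m|\eta|^2\bigr).
\]
By \eqref{eq:bog}, the second variation of the energy is
\begin{equation}\label{eq:Q}
Q(v)=\|\mathcal T_1v\|_{L^2}^2+2\int(T,mw)\cdot\mathcal T_2(v)=\|\mathcal T_1v\|_{L^2}^2+O(\lambda^{1/4})\|v\|_\cH^2 .
\end{equation}
Here we used Lemma \ref{lem:coercive}, Proposition \ref{prop:tension}, and \eqref{eq:w-Lp} with $p=\frac32$.

The infinitesimal gauge transformations are $\cG\xi=(\bfD\xi,\Phi\times\xi)$, and $\cG^*v=-\dv a-\Phi\times\eta$. At a critical point, $Q(v+\cG\xi)=Q(v)$. Define four functionals by
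\[
\mu_0(v)=\int\chi_1\,P\cdot a,\qquad\mu_i(v)=\int_{\Ba_1}x_i\,\Phi\cdot\eta,\quad i=1,2,3 .
\]

\begin{proposition}[Non-degeneracy]\label{prop:nondeg}
For small $\lambda$, every centred low-energy solution satisfies
\[
\|v\|_\cH^2\lesssim Q(v)+\|\cG^*v\|_{L^2}^2+\sum_{i=0}^3\mu_i(v)^2\qquad\text{for all }v\in C_c^\infty .
\]
\end{proposition}

\begin{proof}
We first consider $(A_0,\Phi_0)$. There $T=0$, so applying \eqref{eq:weitz} with cut-offs shows that $\cL_-$ has no kernel in $L^2$. By Theorem \ref{thm:quoted}(4), the kernel of $\cL_+$ in $\cH$ has dimension four. It contains $(P,0)$ and the translation modes $(F_{jk}\,dx^k,P_j)$. The functionals $\mu_1,\mu_2,\mu_3$ vanish on $(P,0)$, and on the translation modes they form a non-zero multiple of the identity matrix. Also $\mu_0(P,0)>0$. So no non-zero element of the kernel is annihilated by all four functionals.

Suppose that the proposition fails. By \eqref{eq:Q}, there are centred low-energy solutions with $\lambda_j\to0$, and $v_j\in C_c^\infty$, such that
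\[
\|v_j\|_\cH=1,\qquad\|\cL_+v_j\|_{L^2}\to0,\qquad\mu_i(v_j)\to0 .
\]
By Lemma \ref{lem:compact}, a subsequence of $v_j$ converges in $L^2_{\mathrm{loc}}$ to an element of the above kernel which is annihilated by every $\mu_i$. The limit is therefore zero. Now write $B+P=2P+T$ in \eqref{eq:weitz}. By Lemma \ref{lem:coercive}, for each fixed $R$,
\[
1\lesssim\|\cL_+v_j\|_{L^2}^2+\|v_j\|_{L^2(\Ba_R)}^2+\|P_j\|_{L^3(|x|>R)}+\|T_j\|_{L^3}.
\]
Let $j\to\infty$ and then $R\to\infty$. The right-hand side tends to zero by \eqref{eq:tails}, the $L^2$-bound on $P_j$, and Proposition \ref{prop:tension}. This is a contradiction.
\end{proof}

\begin{lemma}[Approximate gauge fixing]\label{lem:gauge}
For small $\lambda$, at a centred low-energy solution, the map $\xi\mapsto(\cG^*\cG\xi,\mu_0(\cG\xi))$ sends $C_c^\infty$ onto a dense subspace of $L^2\times\R$.
\end{lemma}

\begin{proof}
Let $(\zeta,s)$ be orthogonal to the range. Then $\cG^*\cG\zeta=-s\,\cG^*(\chi_1P,0)$, so $\zeta$ is smooth. Testing against $\chi_R^2\zeta$ and letting $R\to\infty$ gives $\|\zeta\|_{L^6}\lesssim\|\cG\zeta\|_{L^2}\lesssim|s|$. Next test against $\chi_R\Phi$. Since $\cG^*\cG\Phi=\lambda w\Phi$ and $\zeta\in L^2$, we obtain in the limit
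\[
|s|\int\chi_1|P|^2=\Bigl|\int\lambda w\,\Phi\cdot\zeta\Bigr|\le\lambda\|w\|_{L^{6/5}}\|\zeta\|_{L^6}\lesssim\lambda^{1/6}|s| .
\]
By Lemma \ref{lem:compact}, $\int\chi_1|P|^2\gtrsim1$. Hence $s=0$ for small $\lambda$, and then $\zeta=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

\begin{proof}[Proof of symmetry]
Let $(A,\Phi)$ be a centred low-energy solution with small $\lambda$, and let $X$ be a rotation vector field about the origin. The field
\[
v_X:=(X^jF_{jk}\,dx^k,\ X^jP_j)
\]
differs from the Lie derivative of $(A,\Phi)$ along $X$ by $\cG(X^jA_j)$. It therefore solves the linearisation of \eqref{eq:YMH}. Integrating by parts,
\[
Q(\chi_Rv_X)\lesssim\int|\nabla\chi_R|^2|v_X|^2\lesssim_X\cE(\{r>R\})\longrightarrow0 .
\]
For $i=1,2,3$, the centring gives $\mu_i(v_X)=-\int_{\Ba_1}x_i\,X\cdot\nabla w=\int_{\Ba_1}X^iw=0$. These three functionals also vanish on the range of $\cG$. By Lemma \ref{lem:gauge}, we can choose $\xi_R\in C_c^\infty$ so that $\cG^*$ and $\mu_0$ applied to $\chi_Rv_X-\cG\xi_R$ tend to zero. Proposition \ref{prop:nondeg} then shows that $\cG\xi_R\to v_X$ in $L^2_{\mathrm{loc}}$.

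On a ball about the origin, $\cG$ is injective. Indeed, a non-zero $\xi$ with $\cG\xi=0$ would force all the vectors $P_j(0)$ to be parallel to $\xi(0)$. By Rellich's theorem, $\|\xi\|_{H^1}$ is controlled by $\|\cG\xi\|_{L^2}$ on each such ball. So $\xi_R$ converges locally, and the Lie derivative of $(A,\Phi)$ along $X$ equals $\cG\xi_X$ for a smooth $\xi_X$.

Pass to the radial gauge $x^jA_j=0$. Rotations preserve this condition, so $x^j\partial_j\xi_X=0$ and $\xi_X$ is constant. Integrating along one-parameter groups, we find for each $O\in SO(3)$ a constant gauge rotation $\gamma(O)\in SO(3)$ with $O^*(A,\Phi)=\gamma(O)(A,\Phi)$. Let $J=\nabla\Phi(0)=P(0)$. Then $\gamma(O)=JOJ^{-1}$. These matrices are all orthogonal, so $J^{\mathsf T}J$ is a multiple of the identity. After a constant gauge rotation, $J$ is therefore a negative multiple of the identity and $\gamma(O)=O$.

A configuration in radial gauge with this equivariance has the form \eqref{eq:hedgehog}, with an additional term $r^{-1}K_2(r)(e_j-\hat x_j\hat x)$ in $A_j$. For $\mathcal K=K+iK_2$, the first equation in \eqref{eq:YMH} reads
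\[
\operatorname{Im}(\overline{\mathcal K}\,\mathcal K')=0,\qquad r^2\mathcal K''=\bigl(|\mathcal K|^2-1+r^2H^2\bigr)\mathcal K .
\]
Since $\mathcal K(0)=1$, the first relation gives $K_2=0$ near the origin. The second then gives $K_2\equiv0$.
\end{proof}

\begin{proof}[Proof of uniqueness]
Let $(A,\Phi)$ and $(\tilde A,\tilde\Phi)=(A,\Phi)+v$ be centred low-energy solutions for the same small $\lambda$, both in the gauge just constructed. Passing to the radial gauge preserves $C^\infty_{\mathrm{loc}}$-convergence. By Lemma \ref{lem:compact}, both solutions are therefore close to $(A_0,\Phi_0)$ on any fixed ball when $\lambda$ is small. By \eqref{eq:tails}, both Higgs profiles are close to $1$ outside a fixed ball, and there
\[
|v|\lesssim|P|+|\tilde P|+w+\tilde w .
\]
Hence $\|v\|_{L^\infty}\to0$ as $\lambda\to0$. The energy of a hedgehog is
\begin{equation}\label{eq:radial-energy}
2\pi\int_0^\infty\Bigl(2K'^2+\frac{(1-K^2)^2}{r^2}+r^2H'^2+2K^2H^2+\frac\lambda4r^2(1-H^2)^2\Bigr)\,dr .
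\end{equation}
It follows that $v\in H^1(\R^3)$ and that $A$ is bounded. So \eqref{eq:Q} and Proposition \ref{prop:nondeg} apply to $v$ by density.

By the form of \eqref{eq:hedgehog}, we have $\cG^*v=0$. Also $\mu_0(v)=0$, because the matrix $P$ is symmetric and $a$ is antisymmetric. The other $\mu_i(v)$ vanish by parity. Thus
\[
\|v\|_\cH^2+\|\mathcal T_1v\|_{L^2}^2\lesssim Q(v).
\]
The quartic polynomial $s\mapsto\cE[(A,\Phi)+sv]$ is critical at both $s=0$ and $s=1$, which means that
\[
Q(v)+3\int\mathcal T_1v\cdot\mathcal T_2(v)+2\|\mathcal T_2(v)\|_{L^2}^2=0 .
\]
From \eqref{eq:commutator} and $|\eta|\lesssim|\Phi\cdot\eta|+1_S|\eta|$ we get
\[
\|\mathcal T_2(v)\|_{L^2}\lesssim\|v\|_{L^\infty}\bigl(\|v\|_\cH+\|\mathcal T_1v\|_{L^2}\bigr).
\]
Therefore $Q(v)\lesssim\|v\|_{L^\infty}Q(v)$, and $v=0$ for small $\lambda$.
\end{proof}

\appendix
\section{Existence and gluing}\label{sec:app}

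We complete the proof of Corollary \ref{cor:ground}, taking $\lambda$ small throughout. In charge zero the vacuum is a minimiser.

\begin{proof}[Proof of existence in charge one]
Take a minimising sequence of relaxed configurations, translated so that $0\in S$. By Theorem \ref{thm:quoted}(1), a subsequence converges weakly in $H^1_{\mathrm{loc}}$ after gauge transformations. The limit satisfies $\cE\le4\pi+\delta$ and $\cD(\R^3)\le\delta$ by lower semicontinuity.

By \eqref{eq:local}, we have $w\ge\frac18$ on a ball about the origin whose radius is an absolute constant. This holds along the sequence, and so in the limit. The Sobolev inequality then gives $\cE\ge c$ for the limit, with $c>0$ absolute. Its charge therefore satisfies $c-\delta\le4\pi k\le4\pi+\delta$, and Lemma \ref{lem:upper} forces $k=1$.

The limit is thus a minimiser, and a low-energy solution. By Theorem \ref{thm:unique}, it is unique and is a hedgehog. In particular, every minimiser among hedgehogs is a global minimiser and agrees with it. So it is the 't Hooft-Polyakov monopole.
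\end{proof}

\begin{proof}[Proof of the expansion of the energy]
For the minimiser, Lemma \ref{lem:upper} shows that every point is calm, so it has a tame cluster $C$. By \eqref{eq:shift} and \eqref{eq:cluster-lower} with $h=h_{x_C}$, we have $\delta\ge(2\pi-o(1))m$. Lemma \ref{lem:upper} gives the matching upper bound.
\end{proof}

\begin{proof}[Proof that $I_\lambda(k)\le kI_\lambda(1)$]
This is the usual patching construction; compare \cite[Chapter IV]{JT}. Multiply the profiles $K$ and $1-H$ of the minimiser by $\chi_\rho$. By \eqref{eq:radial-energy}, the resulting hedgehog has energy $E_\rho\to I_\lambda(1)$ as $\rho\to\infty$. For $r\ge2\rho$ it is a Dirac monopole, that is, $|\Phi|=1$, $P=0$ and $B_j=r^{-2}\hat x_j\Phi$.

Choose points $z_1,\dots,z_k$ at mutual distances at least $\ell\gg\rho$, and let $f_i=(x-z_i)/|x-z_i|^3$. On $\Ba(z_i,8\rho)$ write $\sum_{j\ne i}f_j=\nabla\times a_i$, where $a_i\to0$ in $C^1$ as $\ell\to\infty$. The field
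\[
\sum_if_i-\sum_i\nabla\times\bigl(\chi_{4\rho}(\cdot-z_i)\,a_i\bigr)
\]
is divergence-free away from the points $z_i$, and equals $f_i$ on $\Ba(z_i,4\rho)$. Its periods lie in $4\pi\Z$, so it is the curvature of a connection on an oriented plane bundle. Adding a trivial line, spanned by a unit section $\Phi$, gives a configuration with $P=0$ away from the points $z_i$.

On each simply connected shell $\{2\rho<|x-z_i|<4\rho\}$, this configuration is gauge-equivalent to the truncated hedgehog centred at $z_i$, so the hedgehogs can be glued in. The resulting $SO(3)$-bundle over $\R^3$ is trivial. The configuration has charge $k$ by Lemma \ref{lem:flux}, and its energy tends to $kE_\rho$ as $\ell\to\infty$. Letting $\rho\to\infty$ gives the bound.

Together with Theorem \ref{thm:main}, this shows that $I_\lambda(k)=kI_\lambda(1)$, and that the infimum is not attained for $k\ge2$.
\end{proof}

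\end{document}
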